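\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Ultrametricity in three dimensions: A nearest-neighbor spin glass with a two-level Ruelle cascade.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the hierarchical organization of states known from mean-field spin glasses occurs in a nearest-neighbor model in every dimension $d\geq 3$. The model has two layers of $M$-valued spins, independent centered Gaussian couplings, and an arbitrarily weak random interaction between the layers. For $M$ large but fixed, its overlap array on all large tori is close in distribution to that of a Ruelle cascade with two steps of replica symmetry breaking. The couplings do not depend on the volume and no perturbation is added. If the interaction between the layers is removed, ultrametricity fails.
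\end{abstract}

\section{Introduction and main result.}

Let $V=(\Z/L\Z)^d$ with $L\geq3$, let $N=L^d$, and let $E$ be the set of nearest-neighbor edges, each oriented in the positive direction of its axis. A configuration $\sigma=(a,b)$ assigns two spins $\sigma_x=(a_x,b_x)\in(\Z/M\Z)^2$ to every site. Given $0<m_1<m_2<1$, a small $\eps>0$ and $\gamma\geq0$, put
$$
\lambda=\log M,\qquad t_1=\eps\lambda,\qquad t_2=\eps^{3/2}\lambda,\qquad v_j=\frac{2\lambda}{m_j^2}-dt_j ,
$$
and consider the Hamiltonian
\begin{align}
H(\sigma)={}&\sum_{x\in V}\Bigl(\sqrt{v_1}\,g^1_x(a_x)+\sqrt{v_2}\,g^2_x(b_x)+\gamma\, g^0_x(a_x,b_x)\Bigr)\nonumber\\
&+\sum_{e=(x,y)\in E}\Bigl(\sqrt{t_1}\,g^1_e(a_x,a_y)+\sqrt{t_2}\,g^2_e(b_x,b_y)\Bigr),
\label{Ham}
\end{align}
in which all values of all the functions $g$ are independent standard Gaussian variables. Each layer is a lattice version of the random energy model, and the layers interact through the term with coefficient $\gamma$. The Gibbs measure is $G(\sigma)=e^{H(\sigma)}/Z$, and $\la\cdot\ra$ denotes the average over independent replicas $\sigma^1,\sigma^2,\ldots$ from $G$. Let $R^a_{l,l'}$, $R^b_{l,l'}$ and $R^{ab}_{l,l'}$ be the fractions of sites at which $\sigma^l$ and $\sigma^{l'}$ agree in the first layer, in the second layer, and in both. The overlap is
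$$
R_{l,l'}=\tfrac12\bigl(R^a_{l,l'}+R^b_{l,l'}\bigr).
$$

Let $R^*$ be the overlap array of the Ruelle cascade \cite{Ru} in which the overlap takes the values $0,\frac12,1$ with probabilities $m_1,\ m_2-m_1,\ 1-m_2$. Among weakly exchangeable arrays with this marginal, it is the only one (see \cite{PB}) that satisfies the Ghirlanda-Guerra identities \cite{GG}
\begin{equation}
\e f\psi(R_{1,n+1})=\frac1n\,\e f\,\e\psi(R_{1,2})+\frac1n\sum_{l=2}^n\e f\psi(R_{1,l}),
\label{GG}
\end{equation}
for all $\psi$ and all functions $f$ of the overlaps of $n$ replicas, and is ultrametric,
\begin{equation}
R_{2,3}\geq\min(R_{1,2},R_{1,3}).
\label{ultra}
\end{equation}

\begin{theorem}\label{Th1}
Let $d\geq3$ and $0<m_1<m_2<1$. There exists $\eps_0=\eps_0(d,m_1,m_2)>0$ such that, for any $0<\eps\leq\eps_0$ and any $\gamma>0$, the array $(R_{l,l'})$ converges in distribution under $\e\la\cdot\ra$ to $R^*$ as $\min(M,L)\to\infty$.
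\end{theorem}

No relation between $M$ and $L$ is required, so the thermodynamic limit can be taken first. Thus, given a small $\eta>0$, one can fix $M$, and with it one nearest-neighbor interaction, so that the following holds on every large torus. The overlap is within $\eta$ of $0$, $\frac12$ and $1$ with probabilities that are within $\eta$ of $m_1$, $m_2-m_1$ and $1-m_2$, and (\ref{ultra}) holds up to $\eta$ with probability at least $1-\eta$. In particular, every limit of the overlap distribution charges three separated intervals, so replica symmetry is broken in at least two steps.

The main work is to prove long-range order at both levels of the hierarchy. For two replicas, let $\tau^a_x=I(a^1_x=a^2_x)$, $\tau^b_x=I(b^1_x=b^2_x)$ and $\tau_x=\tau^a_x\tau^b_x$.

\begin{theorem}\label{Th2}
Let $d,m_1,m_2,\eps$ be as in Theorem \ref{Th1} and let $\gamma\geq0$. There exist $c>0$ and $M_0$ such that, for all $M\geq M_0$, all $L\geq3$ and all $x,y\in V$,
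\begin{equation}
\e\la|\tau^a_x-\tau^a_y|\ra\leq M^{-c},\qquad \e\la|\tau_x-\tau_y|\ra\leq M^{-c}.
\label{LRO}
\end{equation}
\end{theorem}

Ultrametricity was predicted for the Sherrington-Kirkpatrick model in \cite{MPSTV}. After the work of Arguin and Aizenman \cite{AA}, Panchenko derived it from (\ref{GG}), first for overlaps with finitely many values (see \cite{P11}) and then in general \cite{P13}. Unperturbed mixed even $p$-spin models are treated in \cite{AL}. Whether such a hierarchy can exist with short-range interactions is a long-standing question; see \cite{NRS} for a review, and \cite{VKL} for a recent study in the physics literature. The Ghirlanda-Guerra identities and their consequences extend to suitable lattice models \cite{CMS,Read}, but they are also satisfied by a constant overlap. In the Kac limit \cite{FT} the free energy approaches its mean-field value, but this happens in one dimension too and does not imply long-range order. Chatterjee \cite{Cha} found replica symmetry breaking and ultrametricity in the Ising ferromagnet with a random field whose strength vanishes as the volume grows. We know of no earlier proof of a hierarchy with more than one step for a fixed finite-range interaction with independent, identically distributed disorder.

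Our result does not cover the Edwards-Anderson model (see \cite{Pei} for the state of that problem), and for fixed $M$ it determines the law of the overlaps only up to an error that is small with $1/M$. A one-dimensional chain of the type of one layer of (\ref{Ham}) was studied in \cite{FPR}. In mean-field models, the formation of a tree by coupled components is known from \cite{BK} and \cite{P15}.

Theorem \ref{Th2} cannot be obtained by treating the layers separately. However small $\gamma$ is, the interaction changes free energies by an amount proportional to the volume, while an interface costs only its area. Two replicas can be in three phases, which no symmetry relates, and a Peierls argument requires the volume terms of all three to cancel exactly. We cut the torus along a surface and define two free energy gains, $U$ from releasing both layers at the cut and $U^b$ from releasing only the second. We control two independent linear combinations of them, uniformly over surfaces: one through the information that a replica carries about the disorder, and one through the free energies of subsystems. This shows that $U^b$ is nearly deterministic. An entropy inequality for two replicas then shows that its value is of the order of the area, and this is the surface tension at the second level.

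Several tools are borrowed. The log-concavity of the law of the disorder given a replica was used for mean-field models in \cite{Ho,BM}. We also use the F\"ollmer process \cite{Fo}, the argument behind Shearer's inequality \cite{CGFS}, and the coarse graining of contours from the random field Ising model \cite{Ch,FFS,DZ}. The last step, which produces the tree, adapts the idea of \cite{P11} of conditioning on the event that replicas lie in different states.

\section{Proof.}

Constants $C$, and those implicit in $O(\cdot)$, depend only on $d,m_1,m_2$. Constants $c,C'>0$ may depend on all parameters other than $M$ and $L$. We take $\eps$ small and then $M$ large, and $o(\cdot)$ refers to $M\to\infty$, uniformly in $L$. We put
$$
p_j=\sqrt{2\lambda/v_j}=m_j+O(\eps),\qquad 0<p_1<p_2<1 .
$$
A variable $Y$ is called $s$-subgaussian if $\e e^{\theta(Y-\e Y)}\leq e^{\theta^2s^2/2}$ for all real $\theta$. By H\"older's inequality, the parameters $s$ add under sums and integrals.

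\subsection{Local estimates.}

The group of configurations acts on the disorder $g$ by translating the arguments of the couplings. These gauge transformations preserve the Gaussian law $\p$. Let $0$ be the zero configuration and let $\mu$ be the probability measure with density
$$
f(g)=\frac{d\mu}{d\p}=M^{2N}G(0).
$$
This is the law of the disorder in the gauge in which $\sigma^1=0$. Hence $\e\la F(g,\sigma^1)\ra=\e_\mu F(g,0)$ for gauge invariant $F$, and a gauge invariant function of $g$ has the same law under $\p$ and $\mu$. Also, $\e\la I(\sigma^2-\sigma^1\in\mathcal I)\ra=\e_\mu G(\mathcal I)$. The same remarks apply to a \emph{weakened} Hamiltonian, by which we mean (\ref{Ham}) with each of the functions $g^j_x,g^j_e$ multiplied by its own constant in $[0,1]$.

\begin{lemma}\label{Lgauge}
An $s$-Lipschitz function of $g$ is $s$-subgaussian under $\mu$. If $H',H''$ are weakened Hamiltonians and $s^2=\e(H'(0)-H''(0))^2$, then $\log Z'-\log Z''$ is $s$-subgaussian under $\p$ and under $\mu$.
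\end{lemma}
\textbf{Proof.} The function $\log G(0)=H(0)-\log Z$ is concave in $g$, so the first claim is the concentration inequality for strongly log-concave measures \cite[Chapter 5]{BGL}. For the second, write $\log Z'-\log Z''=\int_0^1\la H'-H''\ra_t\,dt$, where $\la\cdot\ra_t$ corresponds to $tH'+(1-t)H''$. By the first claim for this Hamiltonian, $(H'-H'')(\sigma)$ is $s$-subgaussian under $\e\la\cdot\ra_t$. By Jensen's inequality so is its Gibbs average. Finally, $Z'/Z''$ is gauge invariant.
\qed

\begin{lemma}\label{Llocal}
For every edge $(x,y)$, both $\e\la\tau^a_x\ra$ and $\e\la\tau^a_x\tau^a_y\ra$ equal $1-m_1+o(1)$. For every weakened Hamiltonian in which only edge terms are changed, $\e\la\tau^a_x\ra\leq1-m_1+C\eps$. The same holds for $\tau^b$ with $m_2$.
\end{lemma}
\textbf{Proof.} Consider a single layer with variances $v,t$ proportional to $\lambda$ and such that $m=(2\lambda/(v+dt))^{1/2}<1$. Since $\e Z^m\leq\e\sum_ae^{mH(a)}$, its free energy per site is at most $m(v+dt)$.

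For the lower bound, choose thresholds with Gaussian tail probabilities $q_V=e^{-m^2v/2}$ and $q_E=e^{-m^2t/2}$, so that $Mq_Vq_E^d=1$. The number of configurations whose site and edge couplings all exceed these thresholds has mean $1$. A set $A$ contains at most $d|A|$ edges, so the pairs that agree exactly on $A$ contribute at most $1$ to the second moment. Therefore $\max H\geq N(m(v+dt)-o(\lambda))$ with probability at least $2^{-N}$. By Gaussian concentration, the same bound holds for $\e\max H$.

The interaction changes the free energy per site by at most $\gamma^2/2$. Hence, for the variances in (\ref{Ham}) and all nearby multiples of $\lambda$,
$$
N^{-1}\e\log Z=\sum_{j=1,2}\sqrt{2\lambda(v_j+dt_j)}+o(\lambda).
$$
The left side is convex in $\sqrt{v_j}$ and $\sqrt{t_j}$, so its derivatives converge along any sequence $L=L(M)$. Gaussian integration by parts and the symmetries of the torus give the first claim.

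For the second claim, let $\phi(s)$ be $\e\log Z$ with the coefficient of $g^1_x$ replaced by $s$. Let $\phi_*$ be $\e\log Z$ for the system from which $a_x$ and all terms containing it are deleted. Fixing $a_x$ at the maximizer of $g^1_x$ and using Jensen's inequality gives $\phi(s)\geq\phi_*+ss_0(1-o(1))$, where $s_0=\sqrt{2\lambda}$. Averaging the deleted terms inside the logarithm gives $\phi(s_0)\leq\phi_*+s_0^2+C\eps\lambda$. By convexity, at $s=\sqrt{v_1}=s_0/p_1$,
$$
s\bigl(1-\e\la\tau^a_x\ra\bigr)=\phi'(s)\geq\frac{\phi(s)-\phi(s_0)}{s-s_0}\geq s_0(1-C\eps).
$$
The second layer is treated in the same way.
\qed

Integrating by parts once more, we get
\begin{equation}
\e_\mu\, g^j_e(0,0)=\sqrt{t_j}\,(m_j+o(1)).
\label{planted}
\end{equation}

For a positive function $w(a,b)$ of the spins on a set $S$, let $\|w(a,\cdot)\|_q=(\sum_bw(a,b)^q)^{1/q}$ and $\|w\|_{p,q}=(\sum_a\|w(a,\cdot)\|_q^p)^{1/p}$. Associate with it the probability measure
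\begin{equation}
\pi(a,b)=\pi(a)\,\pi(b\,|\,a)=\Bigl(\frac{\|w(a,\cdot)\|_q}{\|w\|_{p,q}}\Bigr)^p\Bigl(\frac{w(a,b)}{\|w(a,\cdot)\|_q}\Bigr)^q .
\label{escort}
\end{equation}

\begin{lemma}\label{Lnorm}
Let $|S|\leq2n$ and $w=w_0\exp\sum_{x\in S}(\sqrt{v_1}g^1_x(a_x)+\sqrt{v_2}g^2_x(b_x))$, where $w_0>0$ is independent of these fields. Then $\|w\|_{p_1,p_2}\leq e^{\eps^2\lambda n}\|w\|_{1,1}$ with probability at least $1-e^{-c\lambda n}$.
\end{lemma}
\textbf{Proof.} The derivatives of $\log\|w\|_{p,q}$ in $1/p$ and $1/q$ are, respectively, the entropy of $a$ and the conditional entropy of $b$ given $a$ under $\pi$. Each is at most the sum of the corresponding one-site entropies. We first decrease $p$ from $1$ to $p_1$, and then $q$ from $1$ to $p_2$.

In the second stage, let $y=q\sqrt{v_2}$, $r_i=\pi(b_x=i\,|\,a)$, $h(r)=-r\log r$ and $\mathcal H=\e\sum_a\pi(a)\sum_ih(r_i)$. The derivatives of $r_i$ and of $\log\pi(a)$ in $g^2_x(i)$ are
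$$
yr_i(1-r_i)\quad\mbox{and}\quad p\sqrt{v_2}\bigl(r_i-\pi(b_x=i)\bigr)\geq-y\,\pi(b_x=i).
$$
Since $0\leq h\leq1/e$, integration by parts gives
$$
y(\mathcal H-2)\leq\e\sum_a\pi(a)\sum_ig^2_x(i)h(r_i)\leq\sqrt{2\lambda}\,\mathcal H+M\,\e\bigl(g^2_x(0)-\sqrt{2\lambda}\bigr)_+\leq\sqrt{2\lambda}\,\mathcal H+1 .
$$
So $\mathcal H\leq\min(\lambda,3q/(q-p_2))$. In the first stage, the same computation with $r_i=\pi(a_x=i)$ and without the outer average gives $\min(\lambda,3p/(p-p_1))$. After integration, the mean of $\log(\|w\|_{p_1,p_2}/\|w\|_{1,1})$ given $w_0$ is at most $Cn\log\lambda$. This quantity is $C\sqrt{\lambda n}$-Lipschitz in the fields on $S$, and Gaussian concentration finishes the proof.
\qed

\subsection{Two additive fields.}

We now distribute $\log f$ and $-\log G(0)$ over the lattice.

Let $X$ be a standard Brownian motion in the space of the disorder, with $X(1)=g$, and extend $\mu$ to paths by the density $f(X(1))$. For $\alpha\in V\cup E$, a subscript $\alpha$ selects the coordinates that belong to the site or edge $\alpha$. Define
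$$
f_t(y)=\e f\bigl(y+\sqrt{1-t}\,g\bigr),\qquad u(t)=\nabla\log f_t(X(t)).
$$
We have $|u_\alpha|\leq C\sqrt\lambda$, because this bound holds for $\nabla_\alpha\log f$. By Girsanov's theorem, $\widetilde X(t)=X(t)-\int_0^tu$ is a Brownian motion under $\mu$. Put
$$
\ell_\alpha=\int_0^1u_\alpha\cdot d\widetilde X_\alpha+\frac12\int_0^1|u_\alpha|^2\,dt .
$$
By It\^o's formula, $\sum_\alpha\ell_\alpha=\log f$. For $F\subset V\cup E$, write $\ell(F)=\sum_{\alpha\in F}\ell_\alpha$. Under $e^{-\ell(F)}\mu$, the coordinates $X_F$ form a standard Brownian motion. Therefore
\begin{equation}
\e_\mu\,\nu(g_F)\,e^{-\ell(F)}=1\quad\mbox{whenever }\nu\geq0\mbox{ and }\e\nu(g_F)=1 .
\label{testl}
\end{equation}
By Jensen's inequality and (\ref{planted}), for every edge $e$,
\begin{equation}
\tfrac12\,\e_\mu\ell_e\geq\tfrac14|\e_\mu g_e|^2\geq\kappa-o(\lambda),\qquad\mbox{where }\ \kappa=\tfrac14(m_1^2t_1+m_2^2t_2).
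\label{kappa}
\end{equation}

For the second field, let $2^{J-1}<L\leq2^J$. For $0\leq j\leq J$, the nested sets $\mathcal C_j=\{\lfloor iL2^{j-J}\rfloor:0\leq i<2^{J-j}\}$ cut $[0,L)$ into half-open intervals with lengths between $2^{j-1}$ and $2^j$. We call their products $j$-cells. The $0$-cells are the sites, and $V$ is the only $J$-cell; we regard $V$ also as a $(J+1)$-cell. The \emph{rank} of a site is the largest $j$ such that one of its coordinates belongs to $\mathcal C_j$. At most a fraction $2d\,2^{-j}$ of the sites have rank $j$.

Order the sites by decreasing rank and, within each rank, in such a way that the sites of any cell are consecutive. Let $\prec_z$ be the translate of this order by $z\in V$, and put
$$
\xi_{x,z}=-\log G\bigl(\sigma_x=0\,\big|\,\sigma_y=0\mbox{ for all }y\prec_zx\bigr),\qquad\xi_x=\frac1N\sum_{z\in V}\xi_{x,z}.
$$
Then $\sum_x\xi_x=-\log G(0)$. For $D\subset V$ and each $z$, the $\mu$-expectation of $G(\sigma_D=0)\exp\sum_{x\in D}\xi_{x,z}$ is
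$$
\e\sum_\sigma G(\sigma_D)\prod_{x\notin D}G(\sigma_x\,|\,\sigma_y,\,y\prec_zx)=1 .
$$
With $\xi(D)=\sum_{x\in D}\xi_x$, Jensen's inequality gives
\begin{equation}
\e_\mu\,G(\sigma_D=0)\,e^{\xi(D)}\leq1 .
\label{testxi}
\end{equation}
Let $\Xi_x$ be $2\lambda$ plus twice the sum of the supremum norms of the terms of (\ref{Ham}) that involve $x$. Then $0\leq\xi_{x,z}\leq\Xi_x$, and $\e_\mu\Xi_x\leq C\lambda$ by gauge invariance.

The next lemma concerns $\xi(\varphi)=\sum_x\varphi(x)\xi_x$ and $\ell(\psi)=\sum_\alpha\psi(\alpha)\ell_\alpha$. We write $\|\nabla\varphi\|_1=\sum_{(x,y)\in E}|\varphi(x)-\varphi(y)|$.

\begin{lemma}\label{Lconc}
For every $\delta>0$ there is $c>0$ with the following property. Let $k\geq0$ be an integer and $n\geq1$. Suppose that $|\varphi|,|\psi|\leq1$, $\|\varphi\|_1,\|\psi\|_1\leq2^kn$ and $\|\nabla\varphi\|_1\leq n$. If $Y$ is $\xi(\varphi)$, or $\ell(\psi)$, or any $\sqrt{\lambda2^kn}$-subgaussian variable, then
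$$
\mu\Bigl(|Y-\e_\mu Y|>\frac{\delta\lambda n}{(k+1)^2}\Bigr)\leq4\exp\bigl(-c\lambda n2^{-3k/2}\bigr).
$$
\end{lemma}
\textbf{Proof.} For each integer $r\geq1$, we will find $C(k+r)2^{rd}\sqrt{\lambda2^kn}$-subgaussian variables $Y',Y''$ such that
\begin{equation}
|Y-Y'|\leq Y'',\qquad\e_\mu Y''\leq C(k+1)2^{-r}\lambda n .
\label{split}
\end{equation}
This suffices, because $|Y-\e_\mu Y|\leq|Y'-\e_\mu Y'|+|Y''-\e_\mu Y''|+2\e_\mu Y''$, and we can take $2^r$ to be a large multiple of $(k+1)^3/\delta$. The resulting powers of $k+1$ are absorbed by $2^{k/2}$.

Let $Y=\ell(\psi)$. The stochastic integral has quadratic variation at most $C\lambda2^kn$. By Pr\'ekopa's theorem, $f_t$ is log-concave. The Hessian of $\log f_t$ is a covariance matrix minus $(1-t)^{-1}$ times the identity, so its norm is at most $(1-t)^{-1}$. Thus $\sum_\alpha\psi(\alpha)|u_\alpha(t)|^2$ is a function of $X(t)$ with Lipschitz constant $C\sqrt{\lambda2^kn}/(1-t)$. It is subgaussian with the same parameter, since $X(t)$ has the log-concave density $f_t$ with respect to the Gaussian law of variance $t\leq1$. We obtain $Y'$ by stopping the time integral at $1-2^{-k-r}$, and take $Y''=C2^{-r}\lambda n$.

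Let $Y=\xi(\varphi)$. Fix $z$, and translate cells and ranks by $z$. For $j\leq k+r$, put $i=\max(j-r,0)$ and let $\varphi_{j,z}$ be the average of $\varphi$ over $i$-cells. For $j>k+r$, put $\varphi_{j,z}=0$. Define
$$
Y_{j,z}=\sum_{x\text{ of rank }j}\varphi_{j,z}(x)\,\xi_{x,z},\qquad Y'=\frac1N\sum_{z\in V}\sum_{j\leq J}Y_{j,z}.
$$
Consider an $i$-cell $P$ inside a $(j+1)$-cell $Q$. The sum of $\xi_{x,z}$ over the sites of rank $j$ in $P$ telescopes to a difference of two logarithms of partition functions. All sites of higher rank are fixed in both. By the Markov property, the sum depends only on the terms of (\ref{Ham}) that involve a site of $Q$ of rank at most $j$, and it is $C\sqrt{\lambda2^{jd}}$-Lipschitz. Different $Q$ use disjoint sets of terms. By the Cauchy-Schwarz inequality, the squared Lipschitz constant of $Y_{j,z}$ is at most
$$
C\lambda2^{jd}\sum_Q\Bigl(\sum_{P\subset Q}|\varphi_{j,z}(P)|\Bigr)^2\leq C\lambda2^{2(j-i)d}\|\varphi\|_2^2\leq C\lambda2^{2rd}2^kn .
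$$
By Lemma \ref{Lgauge}, $Y'$ is subgaussian as required.

Next, $|\varphi-\varphi_{j,z}|\leq\omega_j$ for a function $\omega_j$ that does not depend on $z$. Indeed, take $\omega_j=0$ for $j\leq r$, $\omega_j=|\varphi|$ for $j>k+r$, and in between
$$
\omega_j(x)=C2^{-id}\sum_{|y|_\infty\leq2^i}|\varphi(x+y)-\varphi(x)|,\qquad\|\omega_j\|_1\leq C2^{j-r}n .
$$
A given site has rank $j$ for at most a fraction $2d\,2^{-j}$ of the shifts $z$. Hence
$$
|Y-Y'|\leq Y'':=\sum_x\omega(x)\Xi_x,\qquad\omega=2d\sum_j2^{-j}\omega_j .
$$
Here $\|\omega\|_\infty\leq C$ and $\|\omega\|_1\leq C(k+1)2^{-r}n$. This gives (\ref{split}), and $Y''$ is $C\sqrt{\lambda(k+1)n}$-Lipschitz.
\qed

\subsection{Uniform bounds over contours.}

For $A\subset V$, let $\partial A$ be the set of edges between $A$ and its complement.

\begin{lemma}\label{Ltop}
If $A$ and $V\setminus A$ are non-empty and connected, then the endpoints of $\partial A$ lie on a closed walk of length at most $C|\partial A|$, and one of the two sets has diameter at most $C|\partial A|$.
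\end{lemma}
\textbf{Proof.} Call two edges adjacent if they lie on a common unit square. Each component $\Gamma$ of $\partial A$ meets every unit square in an even number of edges. If all components have at least $L/4$ edges, they can be joined by paths of total length at most $C|\partial A|$, and $V$ itself has diameter at most $C|\partial A|$. Otherwise some $\Gamma$ lies in a box of side $|\Gamma|<L/4$. Lifting the box to $\Z^d$, we see that $\Gamma=\partial F$ for a subset $F$ of the box. Since $\partial F\subset\partial A$, the indicator of $F$ is constant on $A$ and on $V\setminus A$. So $F$ is one of these sets and $\partial A=\Gamma$.
\qed

Let $K$ be a sufficiently large multiple of $\eps^{-2}$. For $z\in V$ and $n\geq1$, let $\mathcal A_n(z)$ be the family of sets $A$ with $|\partial A|=n$ for which some walk from $z$ of length at most $Kn$ visits all endpoints of $\partial A$. This family is closed under complements and has at most $e^{C'n}$ members. Throughout, we put
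$$
\Delta=\eps^2\lambda n,\qquad\mbox{so that}\qquad\Delta=\eps^{1/2}t_2n=\eps t_1n .
$$
We say that a statement about $A$ holds \emph{typically} if, for every $z$ and $n$, it holds for all $A\in\mathcal A_n(z)$ with $\mu$-probability at least $1-\exp(-c\lambda n^{1/4})$. By the union bound, a statement that fails for each $A$ with probability at most $C'e^{-c\lambda n}$ holds typically.

Let $H_D$ be the sum of the terms of (\ref{Ham}) that involve only sites of $D$, and let $Z_D=\sum_{\sigma_D}e^{H_D(\sigma)}$. Define
\begin{align*}
\zeta(D)&=\sum_{x\in D}\Bigl(2\lambda-\xi_x-\ell_x-\frac12\sum_{e\ni x}\ell_e\Bigr),\\
W(D)&=\log Z_D-H_D(0)-\xi(D).
\end{align*}
Both functions vanish at $D=\emptyset$ and at $D=V$. This is the exact cancellation of the volume terms. By translation invariance, it also implies that $\e_\mu\zeta(D)=0$ for all $D$. The next lemma is where $d\geq3$ is needed.

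\begin{lemma}\label{Lchain}
Typically, $|\zeta(A)|\leq\Delta$ and $|W(A)-\e_\mu W(A)|\leq\Delta$.
\end{lemma}
\textbf{Proof.} Let $A_k$ be the union of the $k$-cells in which $A$ occupies more than half of the sites, so that $A_0=A$. We use the isoperimetric inequality in a box $Q$ with sides at most $s$: the smaller of $|A\cap Q|$ and $|Q\setminus A|$ is at most $s$ times the number of edges of $\partial A$ inside $Q$. It gives $|A\,\triangle\,A_k|\leq2^kn$. The function $\varphi_k=I_{A_k}-I_{A_{k+1}}$ is constant on $k$-cells, so
$$
\|\varphi_k\|_1\leq C2^kn,\qquad\|\nabla\varphi_k\|_1\leq Cn .
$$

Call two $k$-cells that share a face in $[0,L)^d$ a discordant pair if exactly one of them belongs to $A_k$. By the same inequality, their union contains at least $2^{k(d-1)}/C$ edges of $\partial A$. Since $d\geq3$, there are at most $q_k=\lfloor Cn4^{-k}\rfloor$ discordant pairs. They determine $A_k$ up to complement. In particular, $A_k$ is $\emptyset$ or $V$ at the first index $k=k_*$ for which $q_k=0$ or $k=J$.

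Let $k<k_*$. In each discordant pair choose a site of the walk, and list these sites in the order of the walk, with repetitions if needed. The $q_k$ successive displacements have total length at most $Kn$, and each site belongs to at most $2d$ pairs. Hence the number of possible $A_k$ is at most
$$
2+2\,(2d)^{q_k}\,2^{dq_k}\binom{\lceil Kn\rceil+dq_k}{dq_k}\leq\exp\bigl(C'(k+1)n4^{-k}\bigr),
$$
and a bound of the same form holds for the pairs $(A_k,A_{k+1})$.

Now write $\zeta(A)$ and $W(A)$ as the sums of their increments from $A_{k+1}$ to $A_k$, $k<k_*$. Up to a constant, $\log Z_D$ is the logarithm of the partition function of a weakened Hamiltonian. By Lemma \ref{Lgauge}, the increments of $\log Z_D$ and $H_D(0)$ are therefore $C\sqrt{\lambda2^kn}$-subgaussian. So Lemma \ref{Lconc} applies to every part of every increment, with $Cn$ in place of $n$ and with $\delta$ a small multiple of $\eps^2$. The deviations that it allows add up to at most $\Delta$. For large $\lambda$, the union bound at scale $k$ costs at most
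$$
C\exp\bigl(-c\lambda n2^{-3k/2}\bigr)\leq C\exp\bigl(-c\lambda n^{1/4}\bigr),
$$
since $4^k\leq Cn$. There are at most $C\log(2n)$ scales.
\qed

\subsection{The cost of an interface.}

Let $A\in\mathcal A_n(z)$ and $B=V\setminus A$. For $D\in\{A,B\}$, let $S_D$ be the set of endpoints of $\partial A$ in $D$, and let $S=S_A\cup S_B$. Let $Z_D(a,b)$ be the part of the sum $Z_D$ in which the spins on $S_D$ equal $(a,b)$, and abbreviate $Z_D(0)=Z_D(0,0)$. The two gains mentioned in the introduction are
$$
U(D)=\log\frac{\|Z_D(\cdot,\cdot)\|_{p_1,p_2}}{Z_D(0)},\qquad U^b(D)=\log\frac{\|Z_D(0,\cdot)\|_{p_2}}{Z_D(0)}\geq0 .
$$
Let $\pi_D$ be the measure (\ref{escort}) for $w=Z_D(\cdot,\cdot)$ and $(p,q)=(p_1,p_2)$. It depends only on the disorder $g_D$ in $H_D$, and
\begin{equation}
T(D):=-\log\pi_D(0)=p_1U(D)+(p_2-p_1)U^b(D).
\label{T}
\end{equation}
We write $H=H_A+H_B+H^1_\partial+H^2_\partial$, where $H^j_\partial$ collects the terms of layer $j$ on $\partial A$. By (\ref{planted}) and Lemma \ref{Lgauge}, typically
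\begin{equation}
H^j_\partial(0)=m_jt_jn+O(\Delta).
\label{Hbdry}
\end{equation}

\begin{lemma}\label{Lgain}
There are non-random numbers $\bar U(D)$ such that, typically, for $D=A,B$,
$$
U^b(A)+U^b(B)\leq\tfrac12m_2t_2n+C\Delta,\qquad T(D)=\kappa n+O(\Delta),\qquad U^b(D)=\bar U(D)+O(\Delta).
$$
\end{lemma}
\textbf{Proof.} All the estimates below hold typically. Lemma \ref{Lnorm} will be applied only to gauge invariant events, so it can be used under $\mu$.

\emph{Step 1.} Lemma \ref{Lnorm} for the marginal of $G$ on $S$ gives $\sum_{\sigma_S}G(\sigma_S)^{p_2}\leq e^{\Delta}$. The configurations $\sigma_S$ with weight below $\exp(-2\Delta/(1-p_2))$ then have total weight at most $e^{-\Delta}$. Hence
\begin{equation}
G(\sigma_S=0)\geq e^{-C\Delta}.
\label{frozen}
\end{equation}
Let $\theta(D)=-\log G(\sigma_D=0\,|\,\sigma_{S_D}=0)=\log Z_D(0)-H_D(0)$. By (\ref{testxi}), Markov's inequality and (\ref{frozen}), $\theta(D)\geq\xi(D)-C\Delta$. By the Markov property, $\theta(A)+\theta(B)=\xi(V)+\log G(\sigma_S=0)\leq\xi(V)$. Therefore
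\begin{equation}
\theta(D)=\xi(D)+O(\Delta).
\label{theta}
\end{equation}
By Lemma \ref{Lnorm}, $Z_D\leq\|Z_D(\cdot,\cdot)\|_{p_1,p_2}\leq e^\Delta Z_D$. Together with Lemma \ref{Lchain}, this gives
\begin{equation}
U(D)=W(D)+O(\Delta)=\e_\mu W(D)+O(\Delta).
\label{Uconc}
\end{equation}

\emph{Step 2.} By gauge symmetry, $\nu(g_D)=M^{2|D|}\pi_D(0)e^{-\theta(D)}$ has mean $1$ under $\p$. Apply (\ref{testl}) and Markov's inequality, with $F$ the set of sites and edges inside $D$. Using (\ref{theta}), we get
$$
T(D)\geq2\lambda|D|-\xi(D)-\ell(F)-C\Delta=\zeta(D)+\tfrac12\ell(\partial A)-C\Delta .
$$
By Lemma \ref{Lchain}, Lemma \ref{Lconc} with $k=0$, and (\ref{kappa}),
\begin{equation}
T(D)\geq\kappa n-C\Delta .
\label{Tlower}
\end{equation}

\emph{Step 3.} Let $Z'$ be the partition function of $H-H^2_\partial$. Restore the variances of the missing terms linearly. The derivative of the mean free energy in the variance of $g^2_{(x,y)}$ is $\frac12(1-\e\la\tau^b_x\tau^b_y\ra)$, which is at least $\frac12m_2-C\eps$ by the second claim of Lemma \ref{Llocal}. The first layer is similar. With Lemma \ref{Lgauge}, we obtain
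$$
\log\frac Z{Z'}\geq\tfrac12m_2t_2n-C\Delta,\qquad\log\frac Z{Z_AZ_B}\geq\tfrac12(m_1t_1+m_2t_2)n-C\Delta .
$$
Lemma \ref{Lnorm} on $S$, for $w=Z_A(\cdot,\cdot)Z_B(\cdot,\cdot)e^{H^1_\partial}$, gives
$$
e^{U^b(A)+U^b(B)}Z_A(0)Z_B(0)e^{H^1_\partial(0)}=\|w(0,\cdot)\|_{p_2}\leq e^\Delta Z'.
$$
We also know that $e^{U(A)+U(B)}Z_A(0)Z_B(0)\leq e^{2\Delta}Z_AZ_B$. On the other hand, by (\ref{frozen}),
$$
Z_A(0)Z_B(0)e^{H^1_\partial(0)+H^2_\partial(0)}=Z\,G(\sigma_S=0)\geq e^{-C\Delta}Z .
$$
Combining these bounds with (\ref{Hbdry}), we find
$$
U^b(A)+U^b(B)\leq\tfrac12m_2t_2n+C\Delta,\qquad U(A)+U(B)\leq\tfrac12(m_1t_1+m_2t_2)n+C\Delta .
$$
Since $p_j=m_j+O(\eps)$, (\ref{T}) gives $T(A)+T(B)\leq2\kappa n+C\Delta$. This matches (\ref{Tlower}) and proves the second claim. The third follows from (\ref{T}) and (\ref{Uconc}), with $\bar U(D)=(\kappa n-p_1\e_\mu W(D))/(p_2-p_1)$.
\qed

We consider two kinds of interfaces. Let $\mathcal I^a(A)$ be the set of configurations with $a_x=0$ on $S_B$ and $a_x\neq0$ everywhere on $S_A$. Let $\mathcal I^b(A)$ be the set of configurations with $\sigma_x=0$ on $S_B$ and $\sigma_x\neq0$ everywhere on $S_A$, and with $a_x\neq0$ at no more than $\eps^2n$ sites of $S_A$.

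\begin{lemma}\label{Lint}
Typically, $\log G(\mathcal I^a(A))\leq-\frac15m_1t_1n$ and $\log G(\mathcal I^b(A))\leq-\bar U(B)+C\Delta$.
\end{lemma}
\textbf{Proof.} Let $\p'$ be the law under which the couplings on $\partial A$ are independent Gaussian variables of variance one, with mean $\sqrt{t_j}$ for $g^j_e(0,0)$ and mean zero otherwise. Given $g_A$ and $g_B$, their law under $\mu$ has a density proportional to $1/Z$ with respect to $\p'$. This density is decreasing in each coordinate. By the Harris inequality, the conditional $\mu$-expectation of an increasing function is at most its expectation $\e'$ under $\p'$.

Since $Z\geq Z_A(0)Z_B(0)e^{H^1_\partial(0)+H^2_\partial(0)}$, we have $G(\mathcal I^a(A))\leq e^{-H^1_\partial(0)-H^2_\partial(0)}\Sigma_1$, where
$$
\Sigma_1=\sum_ae^{H^1_\partial(a,0)}\sum_{b,b'}\frac{Z_A(a,b)Z_B(0,b')}{Z_A(0)Z_B(0)}\,e^{H^2_\partial(b,b')}.
$$
Here $a$ runs over the nowhere vanishing configurations on $S_A$, so that $H^1_\partial(a,0)$ is centered under $\p'$. Using the subadditivity of $x^{p_1}$ for the outer sum and Jensen's inequality for the inner sum, we get
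$$
\e'\Sigma_1^{p_1}\leq\exp\Bigl(p_1\bigl(U(A)+U^b(B)\bigr)+\tfrac12p_1^2t_1n+2t_2n\Bigr).
$$
By Markov's inequality and (\ref{Hbdry}), typically
$$
\log G(\mathcal I^a(A))\leq U(A)+U^b(B)-\tfrac12m_1t_1n+Ct_2n .
$$
By Lemma \ref{Lgain}, $U(A)\leq T(A)/p_1\leq\frac14m_1t_1n+Ct_2n$ and $U^b(B)\leq Ct_2n$. Since $t_2=\eps^{1/2}t_1$, the first claim follows.

Let $\mathcal I_0$ be the part of $\mathcal I^b(A)$ where $a=0$ on all of $S_A$. Then $G(\mathcal I_0)\leq e^{-H^2_\partial(0)}\Sigma_2$, where
$$
\Sigma_2=\sum_b\frac{Z_A(0,b)}{Z_A(0)}\,e^{H^2_\partial(b,0)},\qquad\e'\Sigma_2^{p_2}\leq\exp\Bigl(p_2U^b(A)+\tfrac12p_2^2t_2n\Bigr),
$$
and $b$ runs over the nowhere vanishing configurations. So, typically,
$$
\log G(\mathcal I_0)\leq U^b(A)-\tfrac12m_2t_2n+C\Delta\leq-\bar U(B)+C\Delta,
$$
by Lemma \ref{Lgain}. A general element of $\mathcal I^b(A)$ is moved into $\mathcal I_0$ by setting $\sigma_x=(0,1)$ on $P=\{x\in S_A:a_x\neq0\}$. Hence
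$$
G(\mathcal I^b(A))\leq G(\mathcal I_0)\sum_{P\subset S_A,\ |P|\leq\eps^2n}\exp\sum_{x\in P}\Xi_x .
$$
There are at most $2^n$ sets $P$. Each exponent has mean at most $C\Delta$ and is $C\sqrt{\lambda n}$-Lipschitz, so the last sum is typically at most $e^{C\Delta}$.
\qed

\noindent\textbf{Proof of the first inequality in (\ref{LRO}).} By Lemma \ref{Lint}, for every $z$,
\begin{equation}
\e_\mu G\Bigl(\bigcup_{n\geq1}\bigcup_{A\in\mathcal A_n(z)}\mathcal I^a(A)\Bigr)\leq\sum_{n\geq1}\bigl(e^{-c\lambda n^{1/4}}+e^{C'n-m_1t_1n/5}\bigr)\leq M^{-c}.
\label{Peierls}
\end{equation}
Suppose that $a_x\neq0$ and $a_y=0$. Remove from $V$ the component of $x$ in $\{a\neq0\}$, let $B$ be the component of $y$ in what remains, and let $A=V\setminus B$. Both $A$ and $B$ are connected, and $\sigma\in\mathcal I^a(A)$. By Lemma \ref{Ltop}, $A$ belongs to $\mathcal A_n(x)\cup\mathcal A_n(y)$ for some $n$. It remains to apply (\ref{Peierls}) and to exchange the roles of $x$ and $y$.
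\qed

For the second level we need a lower bound on $\bar U$. It comes from the entropy of two replicas.

\begin{lemma}\label{Lent}
For every $D\in\mathcal A_n(z)$, we have $\bar U(D)\geq t_2n/C$.
\end{lemma}
\textbf{Proof.} Let $\bar\sigma=(\sigma^1,\sigma^2)$, let $\eta^l$ be the restriction of $\sigma^l$ to $S_D$, and let $\Ent$ denote entropy under $\e\la\cdot\ra$. We will bound $\Ent(\eta^1,\eta^2\,|\,g_D)$ from both sides.

Put $s=\e_\mu\xi_x=\Ent(\sigma^1\,|\,g)/N$. By the Markov property, the entropy of $\sigma^l_{D\setminus S_D}$ given $(\eta^l,g_D)$ equals its entropy given $g$ and all the other spins of $\sigma^l$. By the chain rule, this is at most $s|D|$. So
\begin{equation}
\Ent(\eta^1,\eta^2\,|\,g_D)\geq\Ent(\bar\sigma_D\,|\,g_D)-2s|D| .
\label{ent1}
\end{equation}
Attach the variable $(\bar\sigma_x,g_x)$ to each site and the variable $g_e$ to each edge, and compute their entropies relative to the product of the counting and standard Gaussian measures. Since $g$ has law $\p$, the entropy of all the variables is $2sN$, and that of the variables inside $D$ is $\Ent(\bar\sigma_D\,|\,g_D)$.

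Expand the total entropy by the chain rule, listing first the sites and then the edges, and average over all such orders. By the symmetries of the torus, every site contributes the same amount $\alpha$ and every edge the same amount $-\iota$, where $\alpha-d\iota=2s$. There are $d|D|-n/2$ edges inside $D$, and conditioning reduces entropy. Therefore
\begin{equation}
\Ent(\bar\sigma_D\,|\,g_D)\geq\alpha|D|-\iota\bigl(d|D|-n/2\bigr)=2s|D|+\iota n/2 .
\label{ent2}
\end{equation}
Moreover, $\iota$ is at least the mean relative entropy of the law of $g_e$ given $\bar\sigma$ with respect to the Gaussian measure. So $\iota\geq\frac12\e|\e(g_e\,|\,\bar\sigma)|^2$. By (\ref{planted}) and Lemma \ref{Lgauge}, the value of $g^j_e$ used by either replica has mean $\sqrt{t_j}(m_j+o(1))$ and variance at most $1$. By Lemma \ref{Llocal}, the two replicas use different arguments of $g^j_e$ with probability $m_j+o(1)$. With (\ref{ent1}) and (\ref{ent2}), this gives
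\begin{equation}
\Ent(\eta^1,\eta^2\,|\,g_D)\geq\frac n4\sum_{j=1,2}(1+m_j)m_j^2t_j-o(\lambda)n .
\label{entlower}
\end{equation}

For the upper bound, recall that entropy is at most cross entropy with respect to any probability kernel. We first specify $\tau^a_z$, and then $\eta^1$ using $\pi_D$. If $\tau^a_z=0$, we specify $\eta^2$ using $\pi_D$ again. If $\tau^a_z=1$, we specify the first layer of $\eta^2$ by its differences from that of $\eta^1$, at a cost of at most
$$
n\log2+\lambda\sum_{x\in S_D}(1-\tau^a_x),
$$
and then its second layer using $\pi_D(b\,|\,a)$. By the first inequality in (\ref{LRO}), the differences contribute $o(\lambda)n$ to the expectation.

We replace each of the kernels $\pi_D$ and $\pi_D(\cdot\,|\,a)$ by its average with the uniform measure. This adds at most $\log2$ to its cost and makes the cost at most $C\lambda n$, so that events of probability $o(1)$ can be ignored. For each replica, $-\log\pi_D(a,b)$ and $-\log\pi_D(b\,|\,a)$ have the same laws as $T(D)$ and $p_2U^b(D)$ under $\mu$. Lemmas \ref{Llocal} and \ref{Lgain} now give
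$$
\Ent(\eta^1,\eta^2\,|\,g_D)\leq(1+m_1)\kappa n+(1-m_1)p_2\bar U(D)+C\Delta .
$$
When we compare this with (\ref{entlower}), the terms containing $t_1$ cancel, and we are left with
$$
(1-m_1)p_2\bar U(D)\geq\tfrac14(m_2-m_1)m_2^2t_2n-C\Delta .
$$
Since $m_2>m_1$ and $\Delta=\eps^{1/2}t_2n$, the lemma follows.
\qed

\noindent\textbf{Proof of the second inequality in (\ref{LRO}).} By Lemmas \ref{Lint} and \ref{Lent}, the probability in (\ref{Peierls}) is at most $M^{-c}$ also with $\mathcal I^b$ in place of $\mathcal I^a$. Suppose that $\sigma_x\neq0$ and $\sigma_y=0$. Construct connected sets $A\ni x$ and $B\ni y$ as before, now from the set $\{\sigma\neq0\}$. Then $\sigma=0$ on $S_B$ and $\sigma\neq0$ everywhere on $S_A$. With $n=|\partial A|$, a walk of length at most $Cn$ from some $z\in\{x,y\}$ visits all of $\partial A$.

Let $P$ be the set of sites of $S_A$ where $a\neq0$. If $|P|\leq\eps^2n$, then $\sigma\in\mathcal I^b(A)$. Otherwise, remove from $V$ all components of $\{a\neq0\}$ that meet $P$. They lie in $A$. Let $B'$ be the component of the remainder that contains $B$, and let $A'=V\setminus B'$. Then $\sigma\in\mathcal I^a(A')$ and $n'=|\partial A'|\geq|P|>\eps^2n$. Every component of $A'$ has connected complement, and its boundary shares an edge with $\partial A$. By Lemma \ref{Ltop}, a walk from $z$ of length at most $C(n+n')\leq Kn'$ visits all of $\partial A'$. So $A'\in\mathcal A_{n'}(z)$, and (\ref{Peierls}) applies. This completes the proof of Theorem \ref{Th2}.
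\qed

\subsection{Identification of the cascade.}

\textbf{Proof of Theorem \ref{Th1}.} Take any limit in distribution of the arrays $(R^a,R^b,R^{ab})$ along a sequence with $\min(M,L)\to\infty$, and denote it by the same letters. Averaging (\ref{LRO}) over $x$ and $y$ shows that $R^a$ and $R^{ab}$ take only the values $0$ and $1$. By the triangle inequality for the Hamming distance, they are indicators of equivalence relations, of which $R^{ab}$ is the finer. We call the classes of $R^a$ clusters and those of $R^{ab}$ states. Within a cluster, $R^b=R^{ab}$. By Lemma \ref{Llocal},
$$
\e R^a_{1,2}=1-m_1,\qquad\e R^b_{1,2}=1-m_2,\qquad m:=1-\e R^{ab}_{1,2}\geq m_2 .
$$

In the finite system, $Y(\sigma)=\sum_xg^0_x(\sigma_x)$ has variance at most $N$ under $\e\la\cdot\ra$, by Lemma \ref{Lgauge}. For a function $F$ of $n$ replicas, integration by parts gives
$$
\e\la F\,Y(\sigma^1)\ra=\gamma N\,\e\Bigl\la F\Bigl(\sum_{l=1}^nR^{ab}_{1,l}-nR^{ab}_{1,n+1}\Bigr)\Bigr\ra .
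$$
Comparing this with the case $F=1$, we obtain
\begin{equation}
\e FQ_{1,n+1}=\frac1n\,\e F\,\e Q_{1,2}+\frac1n\sum_{l=2}^n\e FQ_{1,l}
\label{linGG}
\end{equation}
for $Q=R^{ab}$, with an error of at most $\|F\|_\infty/(\gamma\sqrt N)$. This is the only place where $\gamma>0$ is used. The fields $g^1_x$ give the same identity for $Q=R^a$. In the limit, both identities hold for every bounded measurable function $F$ of the three overlap arrays of $n$ replicas.

It remains to show that $R^b=0$ between different clusters. For $n\geq2$, let $\Omega_n$ be the event that the replicas $2,\ldots,n$ lie in different states of one cluster, and that replica $1$ lies outside this cluster. Then
$$
I_{\Omega_{n+1}}=I_{\Omega_n}\Bigl(R^a_{2,n+1}-\sum_{l=2}^nR^{ab}_{l,n+1}\Bigr).
$$
As in \cite{P11}, applying (\ref{linGG}) to each term gives
$$
\e FI_{\Omega_{n+1}}=\frac{(n-1)m-m_1}{n}\,\e FI_{\Omega_n}.
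$$
The factor is positive and $\p(\Omega_2)=m_1>0$. So $\e(R^b_{1,2}\,|\,\Omega_n)$ is well defined and does not depend on $n$. On $\Omega_n$ we have $R^b_{l,l'}=0$ for $2\leq l<l'\leq n$, and hence $\sum_{l=2}^nR^b_{1,l}\leq1$ by Bonferroni's inequality. By symmetry,
$$
\e(R^b_{1,2}\,|\,\Omega_2)=\e(R^b_{1,2}\,|\,\Omega_n)\leq\frac1{n-1}.
$$
Letting $n\to\infty$, we conclude that $R^b=R^{ab}$ and $m=m_2$.

Thus $R=(R^a+R^{ab})/2$ is ultrametric and takes the values $0,\frac12,1$ with probabilities $m_1,\ m_2-m_1,\ 1-m_2$. Every function of $R$ is a linear combination of $1$, $R^a$ and $R^{ab}$, so (\ref{linGG}) implies (\ref{GG}). Hence $R$ has the law of $R^*$.
\qed

The condition $\gamma>0$ cannot be dropped. For $\gamma=0$ the layers are independent, and Theorem \ref{Th2} shows that $R^a$ and $R^b$ are, in the limit, indicators of two independent equivalence relations. Each satisfies (\ref{linGG}). The event that $R^a_{1,2}=R^b_{1,3}=1$ and $R^a_{1,3}=R^b_{1,2}=0$ then has probability $m_1(1-m_1)m_2(1-m_2)/4$. On this event, $R_{1,2}=R_{1,3}=\frac12$ and $R_{2,3}=0$, which violates (\ref{ultra}).

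Finally, our proof is limited to two levels because Lemma \ref{Lchain} controls two linear combinations of the boundary gains. A cascade with $k$ levels would require $k$ of them, and we leave this question open.

\end{document}
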